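\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\vol}{\operatorname{vol}}
\allowdisplaybreaks[1]

\begin{document}

\title{The triangle law for products of random matrices\\ with arbitrary entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lyapunov exponents of large Gaussian matrices follow the triangle law, found by C. M. Newman in 1986. It was extended to entries with a bounded density and a fourth moment by M. Isopi and C. M. Newman in 1992. Under the same hypotheses B. Hanin and T. Jiang showed in 2025 that it describes the singular values of a product of $m$ matrices of size $n$ whenever $m,n\to\infty$. In this paper we assume only a finite variance. We prove that the Lyapunov exponents follow the triangle law if and only if the entry distribution is log-H\"older continuous with some positive exponent. For finite products the law holds for every entry distribution as long as $\ln m=o(n^2)$, and this condition is necessary if the distribution has an atom. Both results for finite products extend to the moduli of the eigenvalues. We also find the order of the corank of a long product of discrete random matrices.
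\end{abstract}

\section{Introduction}

The singular values of a long product of independent, identically distributed random matrices grow at deterministic exponential rates, the Lyapunov exponents \cite{FK,Os}. To fix the model, let $\xi$ be a real random variable of variance $1$. Let $X_1,X_2,\dots$ be independent $n\times n$ matrices whose entries are independent copies of $\xi/\sqrt n$, and put $\Pi_m=X_m\cdots X_1$. Write $s_1\ge s_2\ge\cdots$ for singular values. The exponents are the almost sure limits $\gamma_i=\lim_m\frac1m\ln s_i(\Pi_m)\in[-\infty,\infty)$, and we consider the measures
\[
\nu_{n,m}=\frac1n\sum_{i=1}^n\delta_{s_i(\Pi_m)^{2/m}},\qquad
\nu_{n,\infty}=\frac1n\sum_{i=1}^n\delta_{\exp(2\gamma_i)} .
\]

For Gaussian entries C. M. Newman \cite{Ne} showed that $\nu_{n,\infty}$ converges to the uniform distribution $\nu$ on $[0,1]$. The numbers $e^{\gamma_i}$ then have limiting density $2x$, which explains the name \emph{triangle law}. Free probability gives the same limit if first $n\to\infty$ and then $m\to\infty$, see V. Kargin \cite{Ka}, G. H. Tucci \cite{Tu}, and U. Haagerup and S. M\"oller \cite{HM}. In that order only the variance of $\xi$ matters. This raises the problem of deciding for which distributions, and for how many factors, the triangle law is valid.

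M. Isopi and C. M. Newman \cite{IN} proved $\nu_{n,\infty}\to\nu$ for centred entries with a bounded density and a fourth moment. The simultaneous limit was treated by B. Hanin and G. Paouris \cite{HP} for Gaussian entries. The most general result known to us is due to B. Hanin and T. Jiang, who also give a rate of convergence.

\begin{theorem}[\cite{HJ}]
Suppose that $\xi$ has mean zero, a finite fourth moment and a bounded density. If $m=m_n\to\infty$, then $\nu_{n,m}\to\nu$ weakly in probability.
\end{theorem}

The density assumption excludes the basic case of random signs, and there the difficulty is real. Once $m$ is much larger than $2^n$, some of the factors are singular. We show that the law nevertheless survives far beyond this point, and we find where it ends. Put
\[
Q(r)=\sup_{a\in\R}\Prob(|\xi-a|\le r).
\]
We call $\xi$ \emph{log-H\"older} if there is an $\alpha>0$ such that $Q(r)\le(\ln\frac1r)^{-\alpha}$ for all small $r>0$.

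\begin{theorem}\label{thm:main}
Let $\xi$ be a real random variable of variance $1$.
\begin{enumerate}[(a)]
\item If $m=m_n\to\infty$ and $\ln m=o(n^2)$, then $\nu_{n,m}\to\nu$ weakly in probability. If $\xi$ has an atom, the condition $\ln m=o(n^2)$ is also necessary.
\item The following are equivalent:
\begin{enumerate}[(i)]
\item $\xi$ is log-H\"older;
\item $\nu_{n,m}\to\nu$ weakly in probability for every sequence $m=m_n\to\infty$;
\item $\nu_{n,\infty}\to\nu$ weakly.
\end{enumerate}
If these fail, then $\gamma_2=\dots=\gamma_n=-\infty$ for every $n\ge2$.
\end{enumerate}
\end{theorem}

Thus the Lyapunov spectrum either obeys the triangle law or collapses completely. The mean of $\xi$ plays no role. We do not obtain a rate of convergence.

Our starting point is the idea of \cite{HM}. There the law of large numbers for $\boxtimes$ is proved one quantile at a time: on the exponential scale the $t$-quantile of $\mu^{\boxtimes\ell}$ is $S_\mu(t-1)^{-\ell}$, so quantiles multiply, whatever the tails of $\mu$ at $0$ and $\infty$ may be. We follow a single quantile through the matrix product in the same way, and so avoid relying on its determinant, which may vanish. For short pieces of the product the quantile is given by \cite{HM}. When two pieces are joined by a further random factor their quantiles multiply, up to an error in the size and a random error in the index. We join the pieces along a binary tree, somewhat as in multiscale arguments for cocycles \cite{GS}. The errors in the index then add up only along branches, which have length $O(\ln m)$.

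Section \ref{sec:prel} collects the input from free probability and some elementary tools, and Section \ref{sec:small} estimates the errors made in one joining. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, where we also determine the order of the corank of $\Pi_m$. Section \ref{sec:eig} treats the eigenvalues, and Section \ref{sec:ex} gives examples.

\section{Preliminaries}\label{sec:prel}

The letters $c,C$ denote positive constants, which may change from line to line and may depend on the law of $\xi$ and on parameters declared fixed. The same dependence is allowed in the phrase ``for large $n$''. An event holds \emph{with high probability} if its probability tends to $1$ as $n\to\infty$. We write $\ln^\pm x=\max(\pm\ln x,0)$, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The function $Q$ is called the concentration function of $\xi$. Since $\xi$ is not constant, we can fix $r_0>0$ with $q=Q(r_0)<1$.

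We use two results from free probability.

\begin{lemma}[{\cite[Theorem 2]{HM}}]\label{lem:HM}
Let $\mu$ be a probability measure on $(0,\infty)$ which is not a point mass, and let $S_\mu$ be its $S$-transform. For $0<t<1$,
\[
\lim_{\ell\to\infty}\mu^{\boxtimes\ell}\big([0,S_\mu(t-1)^{-\ell}]\big)=t .
\]
\end{lemma}

\begin{lemma}[\cite{AGT,GKT}]\label{lem:fixed}
Let $\E\xi=0$ and fix $\ell$. As $n\to\infty$, the empirical eigenvalue distribution of $\Pi_\ell^T\Pi_\ell$ converges weakly in probability to $\mu^{\boxtimes\ell}$, where $\mu$ is the free Poisson law, with $S_\mu(z)=1/(1+z)$.
\end{lemma}

A non-zero mean changes $\Pi_\ell$ by a matrix of rank at most $\ell$, so Lemma \ref{lem:fixed} holds for any mean. Since $S_\mu(t-1)^{-1}=t$, the two lemmas give the following.

\begin{lemma}\label{lem:leaf}
Let $t,\delta>0$ with $t+\delta<1$, and put $k_0=\lceil(1-t-\delta)n\rceil$. For every sufficiently large fixed $\ell$ we have $s_{k_0}(\Pi_\ell)\ge t^{\ell/2}$ with high probability.
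\end{lemma}

For $k\times k$ matrices and $i+j<k$, the max-min principle gives
\begin{equation}\label{eq:weyl}
s_{k-i-j}(AA')\ge s_{k-i}(A)\,s_{k-j}(A').
\end{equation}
The next lemma is our finite-dimensional form of the multiplicativity of quantiles.

\begin{lemma}\label{lem:glue}
Let $A,A',X$ be $n\times n$ matrices and $0\le j<k\le n$. Let the columns of $V$ be the first $k$ left singular vectors of $A$, and the columns of $W$ the first $k$ right singular vectors of $A'$. Then
\[
s_{k-j}(A'XA)\ge s_k(A')\,s_k(A)\,s_{k-j}(W^TXV).
\]
\end{lemma}

\begin{proof}
The matrix $A'XA$ has the $k\times k$ compression $\Delta'\,W^TXV\,\Delta$, where $\Delta$ and $\Delta'$ are the diagonal matrices of the $k$ largest singular values of $A$ and $A'$. Compression does not increase singular values, so the claim follows from \eqref{eq:weyl}.
\end{proof}

We select coordinates in two standard ways. The first is the maximal volume principle (see \cite{GT}), and the second is Gram--Schmidt with pivoting.

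\begin{lemma}\label{lem:maxvol}
Let $V$ be an $n\times k$ matrix with orthonormal columns. There is a set $J$ of $k$ rows such that the submatrix $V_J$ satisfies
\[
\|V_J^{-1}\|\le n,\qquad s_{k-j+1}(V_J)\ge 2^{-n/(2j)}\quad(1\le j\le k).
\]
\end{lemma}

\begin{proof}
Let $J$ maximise $|\det V_J|$. By Cramer's rule the entries of $VV_J^{-1}$ have modulus at most $1$, which gives the first bound. By the Cauchy--Binet formula $|\det V_J|\ge2^{-n/2}$. As all singular values of $V_J$ are at most $1$, the second bound follows.
\end{proof}

\begin{lemma}\label{lem:pivot}
A subspace $U\subseteq\R^k$ of dimension $d$ has an orthonormal basis $f_1,\dots,f_d$ such that, for some distinct indices $i_1,\dots,i_d$, the vector $f_a$ vanishes at $i_1,\dots,i_{a-1}$ and $f_a(i_a)^2\ge(d-a+1)/k$.
\end{lemma}

\begin{proof}
The projection $P$ onto $U$ has trace $d$, so $|Pe_{i_1}|^2\ge d/k$ for some $i_1$. Put $f_1=Pe_{i_1}/|Pe_{i_1}|$. The vectors of $U$ orthogonal to $f_1$ vanish at $i_1$, and we continue by induction.
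\end{proof}

This gives a quantitative form of an observation of A. M. Odlyzko \cite{Od}.

\begin{lemma}\label{lem:dist}
Let $z\in\R^k$ have independent coordinates whose concentration functions at $r$ are at most $p<1$. If the subspace $F$ has codimension at least $d\ge1$, then
\[
\Prob\big(\dist(z,F)\le r/\sqrt k\big)\le p^d,\qquad
\Prob\big(\dist(z,F)\le cd/\sqrt k\big)\le e^{-cd},
\]
where $c$ depends only on $r$ and $p$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:pivot} to a $d$-dimensional subspace of $F^\perp$. Reveal first the coordinates outside $\{i_1,\dots,i_d\}$, and then $z_{i_d},\dots,z_{i_1}$. The number $\langle f_a,z\rangle$ is determined when $z_{i_a}$ is revealed, and its modulus exceeds $r|f_a(i_a)|$ with conditional probability at least $1-p$. This proves the first bound. By Hoeffding's inequality, outside an event of probability $e^{-cd}$ this happens for at least $(1-p)d/4$ indices $a\le\lceil d/2\rceil$. Then $\dist(z,F)^2>r^2(1-p)d^2/(8k)$.
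\end{proof}

From now on $\Xi$ is a $k\times k$ matrix of independent copies of $\xi$, the real matrix $D$ is deterministic, and $M=\Xi+D$. Estimates of the following kind can be found in \cite{Ng}.

\begin{lemma}\label{lem:many}
\begin{enumerate}[(a)]
\item For $1\le j\le k$ we have $\Prob\big(s_{k-j+1}(M)\le cj^{3/2}/k\big)\le k^je^{-cj^2}$.
\item Let $M'$ consist of a fixed set of at least $3k/4$ rows of $M$, and let $1\le d\le p\le k/4$. With probability at least $1-k^{p+d}q^{dk/2}$ there is no $d$-dimensional subspace, supported on a set of at most $p$ coordinates, on which $|M'v|\le r_0|v|/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $|Mv|\le\varepsilon|v|$ on a $d$-dimensional subspace of $\R^S$, and apply Lemma \ref{lem:pivot} to this subspace. Since $|Mf_a|\le\varepsilon$, column $i_a$ lies within $\varepsilon\sqrt{k/(d-a+1)}$ of the span of the columns indexed by $S\setminus\{i_1,\dots,i_a\}$. We take a union bound over $S$ and $i_1,\dots,i_d$, and reveal the columns $i_d,\dots,i_1$ last.

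For (a) let $S$ be the set of all indices and $d=j$. The $a$-th span has codimension at least $a$. We apply the second bound of Lemma \ref{lem:dist} for $j/4\le a\le\lceil j/2\rceil$, which gives at least $j/4$ factors $e^{-cj/4}$. For (b) we argue with $M'$ and $|S|=p$. Every span has codimension at least $k/2$, and we apply the first bound of Lemma \ref{lem:dist} $d$ times.
\end{proof}

\section{Estimates for the small singular values}\label{sec:small}

To reach the range $\ln m=o(n^2)$ we must improve the exponent $j^2$ in Lemma \ref{lem:many}(a) to $jk$. In return we can accept an extremely small threshold.

\begin{proposition}\label{prop:small}
The following holds for large $k$.
\begin{enumerate}[(a)]
\item If $\|D\|\le\frac12e^{k^3}$ and $1\le j\le k$, then $\Prob\big(s_{k-j+1}(M)\le e^{-k^9}\big)\le e^{-cjk}$.
\item If $\xi$ is log-H\"older, $b\ge k^C$ and $\|D\|\le\frac12e^b$, then $\Prob\big(s_k(M)\le e^{-b^3}\big)\le b^{-7}$.
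\end{enumerate}
\end{proposition}

For the exact corank of a sign matrix, the bound $e^{-cjk}$ is due to J. Kahn, J. Koml\'os and E. Szemer\'edi \cite{KKS} for $j=1$ (see also \cite{BVW}), to M. Rudelson \cite{Ru} for $j\le c\sqrt k$, and to Z. Hunter, M. Kwan, L. Sauermann and M. Sawhney \cite{HKSS} in general. From \cite{KKS} we take the idea of exchanging rows for more concentrated vectors, which are compared with the rows by a Fourier argument going back to G. Hal\'asz \cite{Ha}. From \cite{HKSS} we take the idea that this comparison should gain a factor exponential in $j$. We need shifts, general entries and approximate kernels, so we give full proofs, with the row space replaced by an ellipsoid.

Let $k$ be large and $b\ge k^3$, and put
\[
B=e^b,\qquad r=2ke^{-b^3},\qquad \Sigma=r^2+M^TM .
\]
The ellipsoid \emph{generated} by vectors $v_i$ is $\{\sum c_iv_i:\sum c_i^2\le1\}$. Let $K$ be generated by the rows $z_1,\dots,z_k$ of $M$ together with $re_1,\dots,re_k$. Thus $K=\{v:v^T\Sigma^{-1}v\le1\}$. For an ellipsoid $\mathcal C$ put
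\[
\rho(\mathcal C)=\sup_{w\in\R^k}\Prob(x\in w+\mathcal C),
\]
where $x$ is a vector of $k$ new independent copies of $\xi$. Note that $\rho(\mathcal C)>0$ if $\mathcal C$ has interior points.

\begin{lemma}\label{lem:swap}
Let $1\le j\le k$, $1/B\le p_0\le1$ and $G\ge90$. Let $y\in\R^k$ be a random vector, independent of $M$, such that
\begin{equation}\label{eq:y}
\Prob\big(|y|>B\text{ or }\dist(y,F)\le1/B\big)\le p_0/2\quad\text{whenever }\dim F<k/4 .
\end{equation}
Put $p(\lambda)=\Prob(y\in\lambda K\mid M)$. Let $E$ be an event determined by $M$ on which $\|M\|\le B$, $s_{k-j+1}(M)\le e^{-b^3}$ and
\begin{equation}\label{eq:gain}
G\,\rho(\lambda K)\le p(2k\lambda)\quad\text{for }1\le\lambda\le e^{b^3/2}.
\end{equation}
Then $\Prob(E)\le(kp_0)^j+(90/G)^{k/4}$.
\end{lemma}

\begin{proof}
Let $E_1$ be the part of $E$ where $\rho(kK)\le p_0$, and let $E_2$ be the rest.

On $E_1$ choose from the vectors $z_i$ and $re_i$ a basis with the largest absolute determinant. By Cramer's rule all these vectors have coefficients in $[-1,1]$ in this basis. The basis contains at least $j$ of the $re_i$. Otherwise some unit vector $u$ with $|Mu|\le e^{-b^3}$ would be orthogonal to those it contains. Then $r|u_i|\le\sqrt k|Mu|$ for all $i$, so $r\le ke^{-b^3}$, which is false.

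Hence the basis omits a set $I$ of $j$ rows. Let $K_I\subseteq K$ be generated by the other rows and all the $re_i$. Then $z_i\in kK_I$ for $i\in I$, and $\rho(kK_I)\le p_0$. Conditioning on the rows outside $I$ and summing over $I$, we get $\Prob(E_1)\le(kp_0)^j$.

On $E_2$ put $T=B^{2k}$. By \eqref{eq:gain}, $p(T)\ge p(2k^2)>p_0\ge e^{-b}$. Since $p\le1$, there is an integer $1\le a\le b+1$ with $p(T^{a+1})\le e\,p(T^a)$. Take the least one and put $\lambda=T^a$. As $T^{b+2}\le e^{b^3/2}$, we obtain
\begin{equation}\label{eq:stable}
G\,\rho\Big(\frac{T\lambda}{2k}K\Big)\le e\,p(\lambda),\qquad p(\lambda)\ge p_0 .
\end{equation}
Let $l=\lceil k/4\rceil$ and let $y_1,\dots,y_l$ be independent copies of $y$. Let $E'$ be the event that $E_2$ holds and that each $y_i$ lies in $\lambda K$, has norm at most $B$, and has distance more than $1/B$ from the span of its predecessors. By \eqref{eq:y}, $\Prob(E'\mid M)\ge(p(\lambda)/2)^l$ on $E_2$.

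On $E'$ complete $y_1,\dots,y_l$ to a basis by vectors $z_i$ and $re_i$, with the largest possible absolute determinant. This basis omits a set $I$ of $l$ rows. Expand an omitted row in the basis. The coefficients of the $z_i$ and $re_i$ lie in $[-1,1]$, so the remaining part $\sum c_iy_i$ has norm at most $kB$. The matrix with columns $y_i$ has least singular value at least $B^{-l}(\sqrt l\,B)^{1-l}$, whence $|c|\le B^{3l}$.

Let $K_I'$ be generated by the $y_i$, the $re_i$ and the rows outside $I$. We have shown that $z_i\in B^kK_I'$ for $i\in I$. Moreover $K_I'\subseteq k\lambda K$ and $kB^k\le T/(2k)$, so \eqref{eq:stable} gives $G\rho(B^kK_I')\le e\,p(\lambda)$. Therefore
\[
\Prob(E_2)\le\E\Big[1_{E'}\Big(\frac2{p(\lambda)}\Big)^l\Big]
\le\Big(\frac{2e}G\Big)^l\sum_{|I|=l}\E\,\frac{1\{z_i\in B^kK_I'\text{ for all }i\in I\}}{\rho(B^kK_I')^l}.
\]
The rows in $I$ are independent of $K_I'$, so each expectation in the sum is at most $1$. There are at most $2^k\le16^l$ terms, and $32e<90$.
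\end{proof}

We now construct two vectors $y$ satisfying \eqref{eq:gain}. The first works for every $\xi$. Let $\tilde\xi$ be the difference of two independent copies of $\xi$. It has variance $2$, so $\beta=\Prob(|\tilde\xi|\ge1)>0$. Put
\[
\kappa=10^4,\qquad \tau=\frac1{16\kappa^2},\qquad N=\big\lceil2\pi^2(4\kappa^2+1)/\beta\big\rceil .
\]

\begin{lemma}\label{lem:fourier}
Let the coordinates of $y$ be independent, each a sum of a Poisson$(\tau)$ number of independent copies of $\tilde\xi$. Fix $M$, and let $U$ be a subspace on which $|Mu|\le e^{-b^3}|u|$. Suppose that there are disjoint sets $J_1,\dots,J_N$ of size $d$ such that each restriction map $U\to\R^{J_a}$ has a right inverse of norm at most $B^2$. Then \eqref{eq:gain} holds with $G=\frac1{14}(\kappa/2)^d$.
\end{lemma}

\begin{proof}
For $\theta\in\R^k$ put
\[
\Psi(\theta)=\sum_{i=1}^k\E(1-\cos\theta_i\tilde\xi),\qquad \|\theta\|_*^2=\tfrac12\lambda^2\theta^T\Sigma\theta,\qquad Z=\int e^{-\|\theta\|_*^2}\,d\theta .
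\]
The characteristic function of $y$ is $e^{-\tau\Psi}$. That of $x$ has modulus at most $e^{-\Psi/2}$, because $s\le e^{s-1}$. The density $Z^{-1}e^{-\|\theta\|_*^2}$ has Fourier transform $\exp(-v^T\Sigma^{-1}v/(2\lambda^2))$, which is at least $e^{-1/2}$ on $\lambda K$. Hence
\begin{equation}\label{eq:esseen}
\rho(\lambda K)\le e^{1/2}Z^{-1}\int e^{-\Psi(\theta)/2-\|\theta\|_*^2}\,d\theta .
\end{equation}
Let $J$ be uniform among $J_1,\dots,J_N$, and let the $w_i$ be independent copies of $\tilde\xi$ conditioned on $|\tilde\xi|\ge1$. By Jensen's inequality, $e^{-\Psi/2}$ is at most the average over $J$ and $w$ of
\[
f(\theta)=\exp\Big(-\frac14\Psi(\theta)-\frac{N\beta}4\sum_{i\in J}(1-\cos w_i\theta_i)\Big).
\]
We fix $J$ and $w$ and estimate the integral of $fe^{-\|\cdot\|_*^2}$.

Choose a linear map $\Theta:\R^J\to U$ of norm at most $B^2$ with $w_i(\Theta s)_i=s_i$ for $i\in J$. Then $\|\Theta s\|_*^2\le\lambda^2r^2B^4|s|^2\le|s|^2/(2k)$. With $\eta=1-1/k$ it follows that
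\begin{equation}\label{eq:flat}
\|\theta\pm\Theta s\|_*^2\ge\eta\|\theta\|_*^2-k\|\Theta s\|_*^2\ge\eta\|\theta\|_*^2-\tfrac12|s|^2 .
\end{equation}
Let $\Gamma$ be the closed subgroup $\{\theta:w_i\theta_i\in2\pi\mathbb Z\text{ for }i\in J\}$. Every $\theta$ is uniquely of the form $\theta_0+\Theta s$ with $\theta_0\in\Gamma$ and $s\in[-\pi,\pi)^J$, and $d\theta=d\theta_0\,ds$ for a Haar measure $d\theta_0$ on $\Gamma$. For fixed $\theta_0$ put
\[
h(s)=\tfrac14\Psi(\theta_0+\Theta s)+4\kappa^2|s|^2,\qquad s\in\R^J .
\]
Since $1-\cos s_i\ge2s_i^2/\pi^2$ on $[-\pi,\pi]$, the choice of $N$ and \eqref{eq:flat} give
\begin{equation}\label{eq:cell}
\int f(\theta)e^{-\|\theta\|_*^2}\,d\theta\le\int_\Gamma e^{-\eta\|\theta_0\|_*^2}\int_{\R^J}e^{-h(s)}\,ds\,d\theta_0 .
\end{equation}

The gain comes from a dilation. As $\Psi(\theta)=\frac12\sum_i\E|1-e^{\mathrm i\theta_i\tilde\xi}|^2$, the function $(\theta,s)\mapsto(\frac14\Psi(\theta)+4\kappa^2|s|^2)^{1/2}$ is even and subadditive. Let $s_0$ minimise $h$. The map $s\mapsto(\theta_0+\Theta s,s)$ is affine and $\kappa$ is an integer, so
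\[
h\big(\kappa s-(\kappa-1)s_0\big)^{1/2}\le\kappa\,h(s)^{1/2}+(\kappa-1)\,h(s_0)^{1/2}\le2\kappa\,h(s)^{1/2}.
\]
A change of variables now shows that
\[
\int_{\R^J} e^{-h(s)}\,ds\le\kappa^{-d}\int_{\R^J} e^{-h(s)/(4\kappa^2)}\,ds
=\kappa^{-d}\int_{\R^J} e^{-\tau\Psi(\theta_0+\Theta s)-|s|^2}\,ds .
\]
Insert this in \eqref{eq:cell} and use \eqref{eq:flat} again. Writing $\theta=\theta_0+\Theta s$, we obtain the upper bound
\[
\kappa^{-d}\int_\Gamma\int_{\R^J}e^{-\tau\Psi(\theta)-\eta^2\|\theta\|_*^2-|s|^2/2}\,ds\,d\theta_0
\le\Big(\frac2\kappa\Big)^d\int_{\R^k}e^{-\tau\Psi(\theta)-\eta^2\|\theta\|_*^2}\,d\theta .
\]
Here we used that $\Theta(2\pi\mathbb Z^J)\subseteq\Gamma$, and that $\sum_{a\in\mathbb Z}e^{-(s+2\pi a)^2/2}\le2$ for real $s$. The last integral equals
\[
\eta^{-k}Z\,\E\exp\Big(-\frac{y^T\Sigma^{-1}y}{2\eta^2\lambda^2}\Big)\le4Z\big(p(2k\lambda)+e^{-2k^2}\big)\le8Z\,p(2k\lambda),
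\]
because $\Prob(y=0)\ge e^{-\tau k}$. As $8e^{1/2}<14$, the lemma follows from \eqref{eq:esseen}.
\end{proof}

The second construction needs $\xi$ to have no atoms. Cut $\R$ into $R\ge2$ consecutive intervals, each of probability $1/R$. Split the coordinates into two sets $S_1,S_2$ of size at least $\lfloor k/2\rfloor$, and write $x=x^1+x^2$ accordingly. The \emph{box} of $x^a$ is the product of the intervals containing its coordinates in $S_a$. Let $y^a$ be the difference between $x^a$ and a conditionally independent copy of $x^a$ given its box. Let $y$ be $y^1$ or $y^2$ with probability $\frac12$ each.

\begin{lemma}\label{lem:box}
If $Q(\sqrt k/B)<1/R$ and $s_k(M)\le e^{-b^3}$, then this vector $y$ satisfies \eqref{eq:gain} with $G=(R/(32k))^{1/2}$.
\end{lemma}

\begin{proof}
Fix $M$. Put $\mathcal C=k\lambda K$ and $\Phi_v=\vol(\mathcal C)^{-1/2}1_{v+\mathcal C}\in L^2(\R^k)$. Then $\langle\Phi_v,\Phi_{v'}\rangle=\chi(v-v')$ for an even function $\chi$ with $0\le\chi\le1_{2\mathcal C}$. On $\lambda K$ we have $\chi\ge(1-1/k)^k\ge\frac14$. Hence for every $w$,
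\[
\tfrac14\Prob(x\in w+\lambda K)\le\langle\E\Phi_{x^1},\E\Phi_{w-x^2}\rangle\le\|\E\Phi_{x^1}\|\,\|\E\Phi_{x^2}\| .
\]
Let $\varphi_a$ be the conditional expectation of $\Phi_{x^a}$ given the box of $x^a$. Then
\[
\|\E\Phi_{x^a}\|^2\le\E\|\varphi_a\|^2=\E\chi(y^a)\le p_a:=\Prob(y^a\in2\mathcal C).
\]

We improve the first of these inequalities for one value of $a$. Take a unit vector $u$ with $|Mu|\le e^{-b^3}$, and assume by symmetry that $S_1$ contains an index with $|u_i|\ge k^{-1/2}$. On a translate of $\mathcal C$ the function $\langle u,\cdot\rangle$ varies by at most $4k\lambda r<1/B$. Divide the boxes into maximal chains, where one step of a chain moves to the next interval in each coordinate with $u_i\ge0$ and to the previous interval in the others. There are at most $kR^{|S_1|-1}$ chains. Every interval is longer than $\sqrt k/B$. So on two boxes of a chain which are at least two steps apart, the values of $\langle u,\cdot\rangle$ differ by at least $1/B$.

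A translate of $\mathcal C$ therefore meets at most two boxes in each chain. This shows that $\Prob(\varphi_1(w)\ne0)\le2k/R$ for every $w$. By the Cauchy--Schwarz inequality at each point, $\|\E\varphi_1\|^2\le(2k/R)\,\E\|\varphi_1\|^2$. Altogether
\[
\rho(\lambda K)\le4(2k/R)^{1/2}\sqrt{p_1p_2}\le(32k/R)^{1/2}\,p(2k\lambda).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
In (a) we take $b=k^3$. In both parts Markov's inequality gives $\Prob(\|M\|>B)\le1/B$.

(a) Put $d=\lceil j/2\rceil$. If $Nd>k/4$, the claim follows from Lemma \ref{lem:many}(a), so assume $Nd\le k/4$. By Lemma \ref{lem:many}(b), outside an event of probability $k^{(N+1)d}q^{dk/2}\le e^{-cjk}$ there is no $d$-dimensional subspace supported on at most $Nd$ coordinates on which $|Mv|\le r_0|v|/k$. Let $E$ be the event that there is no such subspace, that $\|M\|\le B$, and that $s_{k-j+1}(M)\le e^{-b^3}$.

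On $E$ choose a $j$-dimensional subspace $U$ on which $|Mu|\le e^{-b^3}|u|$. Let $|S|\le Nd$, and let $P$ be the projection onto the coordinates outside $S$. We claim that $s_d(P|_U)\ge kB^{-2}$. If not, then $|Pu|\le kB^{-2}|u|$ on a subspace of $U$ of dimension $j-d+1\ge d$. There $v=u-Pu$ satisfies $|v|\ge|u|/2$ and
\[
|Mv|\le(e^{-b^3}+k/B)|u|\le r_0|v|/k,
\]
contrary to the definition of $E$.

Apply Lemma \ref{lem:maxvol} to the first $d$ left singular vectors of $P|_U$. It gives a set $J$ of size $d$, disjoint from $S$, for which $U\to\R^J$ has a right inverse of norm at most $B^2$. Repeating this $N$ times, with $S$ the union of the earlier sets, we obtain the hypothesis of Lemma \ref{lem:fourier}. Thus \eqref{eq:gain} holds on $E$ with $G=5000^d/14\ge90e^d$.

The coordinates of the vector $y$ in Lemma \ref{lem:fourier} have a fixed non-constant law of finite variance. By Lemma \ref{lem:dist} and Markov's inequality, \eqref{eq:y} holds with $p_0=e^{-ck}$. Lemma \ref{lem:swap} gives $\Prob(E)\le(ke^{-ck})^j+e^{-dk/4}$, which proves (a).

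(b) We may assume $\alpha\le1$. Put $R=\lfloor(b/2)^{\alpha/2}\rfloor$, so that $Q(\sqrt k/B)\le R^{-2}$. Choose $C\ge3$ such that $b\ge k^C$ implies $R\ge k^3$. The coordinates of $y^a$ in $S_a$ are independent, and their concentration functions at $\sqrt k/B$ are at most $RQ(\sqrt k/B)\le1/R$. By Lemma \ref{lem:dist}, applied in $\R^{S_a}$, and Markov's inequality, \eqref{eq:y} holds with $p_0=4R^{-k/5}\ge1/B$. The constant $G$ of Lemma \ref{lem:box} is at least $90R^{1/4}$. Lemma \ref{lem:swap} with $j=1$ now gives, for large $k$,
\[
\Prob\big(s_k(M)\le e^{-b^3}\big)\le e^{-b}+4kR^{-k/5}+R^{-k/16}\le b^{-7}.\qedhere
\]
\end{proof}

We restate these estimates for the compressions which occur in Lemma \ref{lem:glue}.

\begin{proposition}\label{prop:comp}
Fix $\delta>0$. Let $n$ be large and $\delta n\le k\le n$. Let $V,W$ be deterministic $n\times k$ matrices with orthonormal columns, and put $Y=W^TX_1V$. Then
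\begin{enumerate}[(a)]
\item $\Prob\big(s_{k-j}(Y)<e^{-Cn/j}\big)\le e^{-cj^2}$ for $n^{2/3}\le j<k$;
\item $\Prob\big(s_{k-j+1}(Y)<e^{-n^{10}}\big)\le e^{-cjn}$ for $1\le j\le k$;
\item $\E(\ln^-s_k(Y))^2\le n^C$ if $\xi$ is log-H\"older.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $J$ for $V$ and $I$ for $W$ by Lemma \ref{lem:maxvol}. Let $\Xi$ be the $I\times J$ block of $\sqrt nX_1$, and let $X'$ be $X_1$ with this block set to zero. Then
\[
Y=n^{-1/2}W_I^T(\Xi+D)V_J,\qquad D=\sqrt n\,(WW_I^{-1})^TX'\,VV_J^{-1},
\]
and $D$ is independent of $\Xi$. We condition on $D$.

For (a) put $i=\lfloor j/3\rfloor$. By \eqref{eq:weyl} and Lemmas \ref{lem:maxvol} and \ref{lem:many}(a), we have $s_{k-j}(Y)\ge c\,2^{-n/i}(i/n)^{3/2}$ outside an event of probability $n^ie^{-ci^2}$. This gives (a).

Next, $s_i(Y)\ge n^{-5/2}s_i(\Xi+D)$ for every $i$. Also $\|D\|\le n^{5/2}\|X_1\|_2$, so $\Prob(\|D\|>\frac12e^b)\le e^{-b}$ for $b\ge k^3$. Now (b) follows from Proposition \ref{prop:small}(a). Proposition \ref{prop:small}(b) gives $\Prob(\ln^-s_k(Y)>b^3+\frac52\ln n)\le2b^{-7}$ for $b\ge k^C$, and integration yields (c).
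\end{proof}

\section{Proof of the main result}\label{sec:main}

In this section $m=m_n\to\infty$. For a probability measure $\sigma$ on $[0,\infty)$ with compact support and $0<t<1$ put
\begin{equation}\label{eq:Lambda}
\Lambda(\sigma,t)=\int\ln^+\frac xt\,d\sigma(x)=\int_t^\infty\sigma((x,\infty))\,\frac{dx}x .
\end{equation}
For $t<t'$, the quotient $(\Lambda(\sigma,t)-\Lambda(\sigma,t'))/\ln(t'/t)$ lies between $\sigma((t',\infty))$ and $\sigma((t,\infty))$. So random measures $\sigma_n$ converge to $\nu$ weakly in probability as soon as $\Lambda(\sigma_n,t)\to\Lambda(\nu,t)$ in probability for all $0<t<1$. The upper bound is a first moment computation.

\begin{lemma}\label{lem:upper}
For $0<t<1$ and $\varepsilon>0$ we have $\Lambda(\nu_{n,m},t)\le\Lambda(\nu,t)+\varepsilon$ with high probability.
\end{lemma}

\begin{proof}
Put $a=\E\xi$, and let $A$ be a deterministic $n\times k$ matrix. The rows of $X_1A$ are independent with second moment matrix $n^{-1}A^T(1+a^2\mathbf 1\mathbf 1^T)A$. The expected squared determinant of $k$ of them is $k!$ times the determinant of this matrix. By the Cauchy--Binet formula,
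\[
\E\det(A^TX_1^TX_1A)\le g_k\det(A^TA),\qquad g_k=(1+a^2n)\prod_{i=0}^{k-1}\Big(1-\frac in\Big).
\]
By iteration, each principal $k\times k$ minor of $\Pi_m^T\Pi_m$ has expectation at most $g_k^m$. Hence
\[
\E\,e^{mn\Lambda(\nu_{n,m},t)}\le\E\det(1+t^{-m}\Pi_m^T\Pi_m)\le2^n\max_k\,(g_kt^{-k})^m .
\]
Moreover $\ln\max_kg_kt^{-k}=\ln(1+a^2n)+\sum_{i=1}^n\ln^+\frac i{nt}=n\Lambda(\nu,t)+o(n)$. The lemma follows from Markov's inequality.
\end{proof}

For the lower bound we follow one quantile through the product.

\begin{lemma}\label{lem:lower}
Assume that (A) $\ln m=o(n^2)$, or that (B) $\xi$ is log-H\"older. Let $0<t<1$ and $0<\delta\le(1-t)/4$. With high probability at least $(1-t-3\delta)n$ of the numbers $s_i(\Pi_m)^{2/m}$ are at least $te^{-4\delta}$.
\end{lemma}

\begin{proof}
Fix $L$ so large that Lemma \ref{lem:leaf} applies to all $\ell\ge L$. Choose $H$ with $L+1\le(m+1)2^{-H}<2(L+1)$. We can cut $\Pi_m$ into $2^H$ products with lengths between $L$ and $2L+1$, separated by single factors. These products are the leaves of a complete binary tree, and the separating factors are its inner vertices. Thus each vertex $v$ carries a product $\Pi_v$. The root carries $\Pi_m$, and
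\[
\Pi_v=\Pi_{v''}X_v\Pi_{v'}
\]
if $v$ has children $v',v''$. The leaves have height $0$. There are $2^{H-h}\le2^{-h}m/L$ vertices of height $h$.

We give each vertex an index $k_v$ and a cost $c_v\ge0$. For a leaf of length $\ell$ put
\[
k_v=k_0=\lceil(1-t-\delta)n\rceil,\qquad c_v=\ln^-\big(t^{-\ell/2}s_{k_0}(\Pi_v)\big).
\]
For $v$ of height $h\ge1$ put $k=\min(k_{v'},k_{v''})$ and $\bar k=\max(k,\lceil\delta n\rceil)$. Let $Y_v=W^TX_vV$ be the $\bar k\times\bar k$ compression of Lemma \ref{lem:glue}, with $A=\Pi_{v'}$ and $A'=\Pi_{v''}$. In case (A) let $\zeta_v$ be the number of singular values of $Y_v$ below $e^{-n^{10}}$. In case (B) let $\zeta_v=0$. Put
\[
j_h=\Big\lfloor\frac{\delta n}{2h^2}\Big\rfloor,\qquad k_v=k-j_h-\zeta_v,\qquad c_v=\ln^-s_{\bar k-j_h-\zeta_v}(Y_v),
\]
with $c_v=0$ if the last index is not positive. The factor $X_v$ is independent of everything of smaller height, so Proposition \ref{prop:comp} applies conditionally to $Y_v$.

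We first bound the loss in the index. Let $\zeta^*$ be the largest sum of the $\zeta_v$ along a branch from a leaf to the root. In case (A), Proposition \ref{prop:comp}(b) shows that $e^{cn\zeta_v/2}$ has conditional expectation at most $2$. There are $2^H$ branches with $H$ inner vertices each, so
\begin{equation}\label{eq:branch}
\Prob(\zeta^*\ge j)\le4^He^{-cjn/2}.
\end{equation}
As $4^H\le m^2=e^{o(n^2)}$, we have $\zeta^*\le\delta n$ with high probability. In case (B) this is trivial.

Since $\sum_hj_h\le\delta n$, on this event every $k_v$ is at least $(1-t-3\delta)n\ge\delta n$, and $\bar k=k$ at every inner vertex. Lemma \ref{lem:glue} then gives
\[
s_{k_v}(\Pi_v)\ge e^{-c_v}s_{k_{v'}}(\Pi_{v'})\,s_{k_{v''}}(\Pi_{v''}).
\]
By induction on the height, and because $t<1$,
\begin{equation}\label{eq:root}
\ln s_{k_{\rm root}}(\Pi_m)\ge\frac m2\ln t-\sum_vc_v .
\end{equation}

Next we bound the costs of the inner vertices. We have $\E c_v^2\le n^C$. In case (A) this holds because $c_v\le n^{10}$, and in case (B) by Proposition \ref{prop:comp}(c). If $h\le(\ln n)^2$, then $n^{2/3}\le j_h<\bar k$, and Proposition \ref{prop:comp}(a) gives $c_v\le Ch^2$ outside an event of probability $e^{-n}$. By the Cauchy--Schwarz inequality $\E c_v\le Ch^2+1$. If $h>(\ln n)^2$, then $\E c_v\le n^C\le2^{h/2}$. So the expected total cost of the inner vertices is at most $C_1m/L$, where $C_1$ does not depend on $L$.

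Finally consider the leaves. Put $j=\lfloor tn/(3L)\rfloor$. A leaf has at most $3L$ factors, and $3Lj\le n-k_0$. By \eqref{eq:weyl}, $c_v\le\sum\ln^-s_{n-j}(X_i)$, the sum running over the factors of the leaf. By Proposition \ref{prop:comp}(a) with $V=W=1$, there are constants $C_L,c_L>0$ with $\Prob(c_v>C_L)\le e^{-c_Ln^2}$.

By Lemma \ref{lem:leaf}, $\Prob(c_v\ne0)\to0$ uniformly over the leaves. So the leaves with $c_v\le C_L$ have expected total cost $o(m)$. In case (A) there are with high probability no other leaves. In case (B) the other leaves have expected total cost $o(m)$, by Proposition \ref{prop:comp}(c) and the Cauchy--Schwarz inequality.

By Markov's inequality $\Prob(\sum_vc_v>2\delta m)\le C_1/(\delta L)+o(1)$. In view of \eqref{eq:root}, the assertion of the lemma fails with probability at most $C_1/(\delta L)+o(1)$. Since $L$ can be taken arbitrarily large, the proof is complete.
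\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (A) or (B). By Lemma \ref{lem:lower}, for $0<x<1$ and $\varepsilon>0$ we have $\nu_{n,m}((x,\infty))\ge1-x-\varepsilon$ with high probability. Riemann sums in \eqref{eq:Lambda} turn this into a lower bound for $\Lambda$. With Lemma \ref{lem:upper} we get
\begin{equation}\label{eq:conv}
\Lambda(\nu_{n,m},t)\to\Lambda(\nu,t)\quad\text{in probability},\qquad0<t<1 .
\end{equation}
This proves the first statement of (a) and the implication (i)$\Rightarrow$(ii).

Suppose that $\xi$ has an atom of mass $p$, and put
\begin{equation}\label{eq:d}
d=\min\Big(n,\Big\lfloor\frac{\ln m}{2n\ln(1/p)}\Big\rfloor\Big).
\end{equation}
The first $d$ rows of a factor coincide with probability at least $p^{dn}\ge m^{-1/2}$. So with high probability this happens for some factor, and then $n-\rank\Pi_m\ge d-1$. If $\ln m\ge\varepsilon n^2$ along a subsequence, then $\nu_{n,m}(\{0\})\ge c$ with high probability along it. This completes (a).

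For fixed $n$ we have $\nu_{n,m}\to\nu_{n,\infty}$ almost surely as $m\to\infty$. Choosing $m_n$ to grow fast enough shows that (ii) implies (iii).

Finally suppose that $\xi$ is not log-H\"older, and fix $n\ge2$. There are arbitrarily small $r$ with $Q(r)>(\ln\frac1r)^{-1/(2n^2)}$. For such $r$, with probability at least $(\ln\frac1r)^{-1/2}$ all entries of $\sqrt nX_1$ lie within $r$ of one number, and then $s_2(X_1)\le r\sqrt n$. Hence $\E\ln^-s_2(X_1)=\infty$, while $\E\ln^+s_1(X_1)<\infty$. The product $s_1s_2$ is submultiplicative, so
\[
2\gamma_2\le\gamma_1+\gamma_2\le\E\ln\big(s_1(X_1)s_2(X_1)\big)=-\infty .
\]
This proves the last statement of (b), and with it (iii)$\Rightarrow$(i).
\end{proof}

The same tree shows how slowly a long product loses rank.

\begin{corollary}\label{cor:rank}
Suppose that $\xi$ has an atom, $m\to\infty$ and $\ln m\le n^2$. Then with high probability
\[
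c\,\frac{\ln m}n-2\le n-\rank\Pi_m\le C\,\frac{\ln m}n .
\]
\end{corollary}

\begin{proof}
The lower bound follows from \eqref{eq:d}. Adding factors cannot increase the rank, so for the upper bound we may assume $m=2^H-1$. Use the construction of case (A) in Lemma \ref{lem:lower}, with empty products at the leaves, $k_0=n$, $j_h=0$ and $\delta=\frac12$. If $\zeta^*\le n/2$, Lemma \ref{lem:glue} gives $s_{n-\zeta^*}(\Pi_m)>0$. So in every case $n-\rank\Pi_m\le2\zeta^*$. Apply \eqref{eq:branch} to the least integer $j>8\ln m/(cn)$. It shows that $\zeta^*\le8\ln m/(cn)$ outside an event of probability $4e^{-cn/4}$.
\end{proof}

\begin{remark}
If $\xi$ has no atoms and is not log-H\"older, Theorem \ref{thm:main} shows that the triangle law holds for $\ln m=o(n^2)$ and fails for sufficiently fast growing $m$. For such distributions we have not located the transition.
\end{remark}

\section{Further results for the eigenvalues}\label{sec:eig}

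Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\Pi_m$, and put $\tilde\nu_{n,m}=\frac1n\sum_i\delta_{|\lambda_i|^{2/m}}$. Convergence of $\tilde\nu_{n,m}$ to $\nu$ is known for fixed $m$ under moment conditions \cite{OS,GKT}, and for complex Gaussian entries and any $m$ \cite{JQ}. Y. Han and Z. Song \cite{HS} recently proved the circular law for doubly stochastic variance profiles, under a regularity condition of Dini type on the entries. Applied to the block cyclic matrix built from $X_1,\dots,X_m$, their theorem gives this convergence for such entries. We now treat all the cases of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:eig}
Let $m=m_n\to\infty$. If $\ln m=o(n^2)$, or if $\xi$ is log-H\"older, then $\tilde\nu_{n,m}\to\nu$ weakly in probability. If $\xi$ has an atom, the condition $\ln m=o(n^2)$ is also necessary.
\end{theorem}

We need a lower bound for one determinant, proved by the method of J. Koml\'os \cite{Ko}. It uses the Kolmogorov--Rogozin inequality \cite{Ro}: if $p$ independent random variables have concentration function at most $q<1$ at some scale, then their sum has concentration function at most $C(p(1-q))^{-1/2}$ at that scale, where $C$ is absolute.

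\begin{lemma}\label{lem:det}
Fix $\varepsilon>0$. For large $k$ and every $D$,
\[
\Prob\big(|\det(\Xi+D)|\le C^{-k}k^{k/2}(2+\|D\|)^{-C}\big)\le\varepsilon .
\]
\end{lemma}

\begin{proof}
We have $|\det M|=\prod_{d=1}^k\Delta_d$, where $\Delta_d$ is the distance from row $k-d+1$ to the span of the first $k-d$ rows. By Lemma \ref{lem:dist} there is a constant $d_0$ such that, outside an event of probability $\varepsilon/3$, we have $\Delta_d>cd/\sqrt k$ for all $d>d_0$.

Let $p$ be a large constant, and let $M'$ consist of the first $k-d_0$ rows. By Lemma \ref{lem:many}(b), outside an event of probability $\varepsilon/3$ we have $\|\Xi\|\le k^2$, and $|M'v|>r_0|v|/k$ for all $v\ne0$ with at most $p$ non-zero coordinates. Then every unit vector $u\in\ker M'$ has more than $p$ coordinates of modulus at least $\sigma=(k+\|D\|)^{-4}$. Indeed, deleting the other coordinates gives a vector $v$ with $|v|\ge\frac12$ and $|M'v|\le k^{-3/2}$.

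For $d\le d_0$ choose a unit vector $u$ orthogonal to the first $k-d$ rows and depending only on them. If it has $p$ coordinates of modulus at least $\sigma$, the Kolmogorov--Rogozin inequality bounds the conditional probability of $\Delta_d\le r_0\sigma$ by $\varepsilon/(3d_0)$, provided $p$ is large enough. Thus with probability at least $1-\varepsilon$,
\[
|\det M|\ge(r_0\sigma)^{d_0}\prod_{d=d_0+1}^k\frac{cd}{\sqrt k}.
\]
The lemma follows from $k!\ge(k/e)^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
The necessity follows from the bound $n-\rank\Pi_m\ge d-1$, with $d$ as in \eqref{eq:d}. For the sufficiency fix $0<t<1$. Weyl's inequalities give $\Lambda(\tilde\nu_{n,m},t)\le\Lambda(\nu_{n,m},t)$. By Lemma \ref{lem:upper} it remains to bound $\Lambda(\tilde\nu_{n,m},t)$ from below.

Put $X=X_m$ and $A=t^{-m/2}\Pi_{m-1}$. Let $\Delta=|\det A_{JI}|$ be the largest modulus of a minor of $A$ of any size, the empty minor being $1$, and let $k=|I|=|J|$. The squares of all minors add up to $\det(1+A^TA)$. By \eqref{eq:conv} for $m-1$ factors,
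\begin{equation}\label{eq:Delta}
\ln\Delta\ge\sum_i\ln^+s_i(A)-n\ln2\ge\frac{mn}2\big(\Lambda(\nu,t)-o(1)\big)
\end{equation}
with high probability. The proof of Lemma \ref{lem:upper} gives $\E\|\Pi_{m-1}\|_2^2\le ng_1^{m-1}$, so $\ln\|A\|\le Cm\ln n$ with high probability. Since $\Delta\le\|A\|^k$, it follows that $k\to\infty$ in probability.

Let $X'$ be $X$ with its $I\times J$ block set to zero, and condition on $A$ and $X'$. For $-1\le z\le1$ regard
\[
\det(1-zXA)=\sum_{|S|=|T|}(-z)^{|S|}\det X_{ST}\det A_{TS}
\]
as a polynomial in the entries of $X_{IJ}$. Each coefficient is a sum of at most $4^n$ terms, each bounded by $\Delta$ times the modulus of a minor of $X'$. These minors are at most $\exp\|X'\|_2^2$, which is at most $e^{Cn}$ with high probability. Then all coefficients are bounded by $e^{Cn}\Delta$.

Let $g(z)$ be the coefficient of the product of the diagonal entries of $X_{IJ}$. It is a polynomial of degree at most $n$ in $z$, and its coefficient of $z^k$ is $\pm\Delta$. By Bernstein's inequality for the ellipse with foci $\pm1$,
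\[
\Delta\le\max_{|z|=1}|g(z)|\le(1+\sqrt2)^n\max_{-1\le z\le1}|g(z)| .
\]So we can choose $z\in[-1,1]$, depending only on $A$ and $X'$, such that $|g(z)|\ge3^{-n}\Delta$ and $1-zX'A$ is invertible.

Let $G$ be the $J\times I$ block of $zA(1-zX'A)^{-1}$. Then $\det(1-zXA)=\det(1-zX'A)\det(1-X_{IJ}G)$. Since $g(z)\ne0$, the matrix $G$ is invertible, and
\[
\det(1-zXA)=g(z)\det(X_{IJ}-G^{-1}).
\]
Up to sign, every entry of $g(z)G^{-1}$ is the coefficient of a monomial of degree $k-1$. Hence $\|G^{-1}\|\le e^{Cn}$.

Apply Lemma \ref{lem:det} with $\Xi=\sqrt nX_{IJ}$ and $D=-\sqrt n\,G^{-1}$, and use $(k/n)^{k/2}\ge e^{-n}$. For each $\varepsilon>0$ we find a constant $C_\varepsilon$ such that $|\det(1-zXA)|\ge e^{-C_\varepsilon n}\Delta$ with probability at least $1-\varepsilon-o(1)$. The eigenvalues of $XA$ are $t^{-m/2}\lambda_i$, so on this event
\[
\frac{mn}2\Lambda(\tilde\nu_{n,m},t)\ge\ln|\det(1-zXA)|-n\ln2\ge\ln\Delta-(C_\varepsilon+1)n .
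\]
As $m\to\infty$, the required lower bound follows from \eqref{eq:Delta}.
\end{proof}

\section{Examples}\label{sec:ex}

First let $\xi=\pm1$ with equal probabilities. Singular factors appear once $m/2^n\to\infty$, and then $\det\Pi_m=0$ with high probability. Nevertheless, by Theorems \ref{thm:main} and \ref{thm:eig}, for $m\to\infty$ both the singular values and the moduli of the eigenvalues follow the triangle law exactly when $\ln m=o(n^2)$. By Corollary \ref{cor:rank}, a product of $\lfloor\exp(n^{3/2})\rfloor$ sign matrices has corank of order only $\sqrt n$. Since no centring is required, the same holds after normalisation for matrices of independent zeros and ones with a fixed success probability in $(0,1)$.

Next suppose that $Q(r)\le Cr^\theta$ for some $\theta>0$. This covers every density in $L^p$ with $p>1$, and also singular laws such as the Cantor distribution. These laws are log-H\"older. So if the variance is $1$, the triangle law holds for the Lyapunov exponents and for every $m\to\infty$.

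The borderline is visible in a family with two parameters. Let $\alpha,\beta\ge0$ be not both zero. Choose $r_1>0$ so small that
\[
F_{\alpha,\beta}(r)=\Big(\ln\frac1r\Big)^{-\alpha}\Big(\ln\ln\frac1r\Big)^{-\beta}
\]
is increasing and concave on $(0,r_1]$. Let $\eta$ be symmetric with $\Prob(|\eta|\le r)=F_{\alpha,\beta}(r)/F_{\alpha,\beta}(r_1)$ for $0<r\le r_1$, and let $\xi_{\alpha,\beta}$ be $\eta$ rescaled to variance $1$. All these variables are bounded and have a density.

\begin{proposition}
The Lyapunov exponents associated with $\xi_{\alpha,\beta}$ follow the triangle law if $\alpha>0$. If $\alpha=0$, then $\nu_{n,\infty}\to\delta_0$.
\end{proposition}

\begin{proof}
The density of $\eta$ is even and decreasing in $|x|$, so its concentration function is $\Prob(|\eta|\le r)$. Thus $\xi_{\alpha,\beta}$ is log-H\"older exactly when $\alpha>0$, and Theorem \ref{thm:main}(b) applies.
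\end{proof}

In particular, bounded entries with a density need not obey the triangle law. On the other hand the law holds for $\xi_{\alpha,0}$ with $0<\alpha\le1$, although $\E\ln|\xi_{\alpha,0}|=-\infty$, so that in dimension one the Lyapunov exponent is $-\infty$.

\begin{thebibliography}{99}

\bibitem{AGT} N. Alexeev, F. G\"otze, A. Tikhomirov: On the asymptotic distribution of singular values of products of large rectangular random matrices. arXiv:1012.2586 (2010).

\bibitem{BVW} J. Bourgain, V. H. Vu, P. M. Wood: On the singularity probability of discrete random matrices. J. Funct. Anal. 258, 559--603 (2010).

\bibitem{FK} H. Furstenberg, H. Kesten: Products of random matrices. Ann. Math. Statist. 31, 457--469 (1960).

\bibitem{GS} M. Goldstein, W. Schlag: H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. Ann. of Math. 154, 155--203 (2001).

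\bibitem{GT} S. A. Goreinov, E. E. Tyrtyshnikov: The maximal-volume concept in approximation by low-rank matrices. Contemp. Math. 280, 47--51 (2001).

\bibitem{GKT} F. G\"otze, H. K\"osters, A. Tikhomirov: Asymptotic spectra of matrix-valued functions of independent random matrices and free probability. Random Matrices Theory Appl. 4, 1550005 (2015).

\bibitem{HM} U. Haagerup, S. M\"oller: The law of large numbers for the free multiplicative convolution. In: Operator Algebra and Dynamics, Springer Proc. Math. Stat. 58, 157--186 (2013).

\bibitem{Ha} G. Hal\'asz: Estimates for the concentration function of combinatorial number theory and probability. Period. Math. Hungar. 8, 197--211 (1977).

\bibitem{HS} Y. Han, Z. Song: A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. arXiv:2611.25547 (2026).

\bibitem{HJ} B. Hanin, T. Jiang: Global universality of singular values in products of many large random matrices. arXiv:2503.07872 (2025).

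\bibitem{HP} B. Hanin, G. Paouris: Non-asymptotic results for singular values of Gaussian matrix products. Geom. Funct. Anal. 31, 268--324 (2021).

\bibitem{HKSS} Z. Hunter, M. Kwan, L. Sauermann, M. Sawhney: On random matrices with large corank. Preprint (2025).

\bibitem{IN} M. Isopi, C. M. Newman: The triangle law for Lyapunov exponents of large random matrices. Comm. Math. Phys. 143, 591--598 (1992).

\bibitem{JQ} T. Jiang, Y. Qi: Empirical distributions of eigenvalues of product ensembles. J. Theoret. Probab. 32, 353--394 (2019).

\bibitem{KKS} J. Kahn, J. Koml\'os, E. Szemer\'edi: On the probability that a random $\pm1$-matrix is singular. J. Amer. Math. Soc. 8, 223--240 (1995).

\bibitem{Ka} V. Kargin: Lyapunov exponents of free operators. J. Funct. Anal. 255, 1874--1888 (2008).

\bibitem{Ko} J. Koml\'os: On the determinant of $(0,1)$ matrices. Studia Sci. Math. Hungar. 2, 7--21 (1967).

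\bibitem{Ne} C. M. Newman: The distribution of Lyapunov exponents: exact results for random matrices. Comm. Math. Phys. 103, 121--126 (1986).

\bibitem{Ng} H. H. Nguyen: Random matrices: overcrowding estimates for the spectrum. J. Funct. Anal. 275, 2197--2224 (2018).

\bibitem{Od} A. M. Odlyzko: On subspaces spanned by random selections of $\pm1$ vectors. J. Combin. Theory Ser. A 47, 124--133 (1988).

\bibitem{OS} S. O'Rourke, A. Soshnikov: Products of independent non-Hermitian random matrices. Electron. J. Probab. 16, 2219--2245 (2011).

\bibitem{Os} V. I. Oseledets: A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems. Trans. Moscow Math. Soc. 19, 197--231 (1968).

\bibitem{Ro} B. A. Rogozin: An estimate for concentration functions. Theory Probab. Appl. 6, 94--97 (1961).

\bibitem{Ru} M. Rudelson: A large deviation inequality for the rank of a random matrix. Ann. Probab. 52 (2024).

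\bibitem{Tu} G. H. Tucci: Limits laws for geometric means of free random variables. Indiana Univ. Math. J. 59, 1--13 (2010).

\end{thebibliography}

\end{document}
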